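\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist{nosep}
\setlist[enumerate,1]{label={\rm(}\emph{\alph*}{\rm)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{paragr}[theorem]{}
\newtheorem*{organisation}{Organization of the paper}
\newtheorem*{notations}{Notation and terminology}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Rel{\mathcal{R}el}
\newcommand\nCat[1]{#1\text{-}\mathcal{C}at}
\newcommand\Strat{\mathcal{S}trat}
\newcommand\CC{\mathcal{C}}
\newcommand\PP{\mathcal{P}}
\newcommand\cD{\mathbf{\Delta}}
\newcommand\tD{t\mathbf{\Delta}}
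\newcommand\Dn[1]{\mathrm{D}_{#1}}
\newcommand\On[1]{\mathcal{O}_{#1}}
\newcommand\pref[1]{\widehat{#1}}
\newcommand\op{\mathrm{op}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Homi{\underline{Hom}}
\DeclareMathOperator\Map{Map}
\DeclareMathOperator\Fun{Fun}
\DeclareMathOperator\Ex{Ex}
\DeclareMathOperator*\colim{colim}

\title{Directed comparison of the $n$-categorical nerves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ara and Maltsiniotis proved that the Street nerve, the cellular nerve and the
multi-simplicial nerve of a strict $n$-category have the same homotopy type. We
allow a set of $1$-cells to be marked and show that, for all
$k\le n\le\infty$, the three nerves define the same weak $(\infty,k)$-category.
Their theorem is the case $k=0$. We then show that each nerve is, up to a
natural weak equivalence, a right Quillen equivalence. In particular, strict
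$n$-categories with marked $1$-cells are a model for all weak
$(\infty,n)$-categories. Both results are cases of a criterion which applies to
an arbitrary nerve functor.
\end{abstract}

\maketitle

\section*{Introduction}

The homotopy type of a strict $n$-category can be computed with the simplicial
nerve of Street, with the cellular nerve or, if $n$ is finite, with the
$n$-simplicial nerve. Ara and Maltsiniotis proved in \cite{AM} that the three
resulting functors to the homotopy category of spaces are isomorphic. Gagna
\cite{Gag} showed that strict $n$-categories model all homotopy types in this
way. A recent preprint of OpenAI \cite{OAI} settles a conjecture of
\cite{AM14}: the Street nerve followed by Kan's functor $\Ex^2$ is a right
Quillen equivalence, for a model structure on $\nCat{n}$ generalizing that of
Thomason \cite{Tho80}.

These results forget the direction of the cells. Yet each of the three nerves
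has a refinement with values in a model of weak higher categories. For $n=1$,
Barwick and Kan \cite{BK} showed that every $(\infty,1)$-category is obtained in
this way, provided that one may mark arrows to be inverted. Let us call
\emph{relative $n$-category} a strict $n$-category $C$ with a set $W$ of
\emph{marked} $1$-cells, containing the identities and closed under
composition. No cell of higher dimension is marked. On the category $\Rel_n$ of
relative $n$-categories, the three nerves take the following form.
\begin{enumerate}
\item The \emph{Street nerve} is a stratified simplicial set. Its thin edges
are the elements of $W$, and a higher simplex is thin if its top cell is an
identity.
\item The \emph{cellular nerve} is the simplicial presheaf on $\Theta_n$ whose
value at $T$ is the nerve of the category of $n$-functors $T\to C$ and strict
transformations with components in $W$.
\item The \emph{$n$-simplicial nerve}, for $n$ finite, is the simplicial
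presheaf on $\cD^n$ defined in the same way from the $n$-categories
$\Delta_{p_1}\wr\dots\wr\Delta_{p_n}$.
\end{enumerate}
For $k\le n$, each target has a model structure presenting the
$(\infty,1)$-category $\CC_k$ of weak $(\infty,k)$-categories. These are the
structure of saturated $k$-complicial sets, and localizations of those of
complete Segal $\Theta_n$-spaces and of $n$-fold complete Segal spaces.

\medbreak

Our main results are the following. The third nerve is only considered for
finite~$n$.

\begin{theorem*}
Let $1\le n\le\infty$ and $0\le k\le n$. The three nerves define isomorphic
functors $L\colon\Rel_n\to\CC_k$. The functor $L$ exhibits $\CC_k$ as the
$(\infty,1)$-categorical localization of $\Rel_n$ at the morphisms that it
inverts.
\end{theorem*}

We call these morphisms \emph{$k$-equivalences}. For $k=0$, they are the
Thomason equivalences, and the first assertion is the theorem of \cite{AM}. The
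range of $k$ cannot be enlarged, since $L$ always takes its values in $\CC_n$.

\begin{theorem*}
Let $n$ and $k$ be as above and let $N\colon\Rel_n\to\pref A$ be one of the
three nerves. There are a right adjoint $U\colon\Rel_n\to\pref A$ and an
objectwise weak equivalence $N\to U$ such that:
\begin{enumerate}
\item $\Rel_n$ has a left proper combinatorial model structure whose weak
equivalences are the $k$-equivalences and whose fibrations are created by $U$;
\item for this structure, $U$ is a right Quillen equivalence.
\end{enumerate}
There is also a single model structure on $\Rel_n$ for which the three functors
$U$ are right Quillen equivalences.
\end{theorem*}

In fact, we characterize the functors $A\to\Rel_n$ whose nerve has these
properties (Theorems \ref{thm:criterion} and \ref{thm:model}, Remark
\ref{rem:converse}). The criterion also covers the nerve defined by the Gray
cubes.

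Let us say what was known. For $n=k=1$, the existence of such a model structure
is the theorem of Barwick and Kan \cite{BK}, and the fact that the cellular
nerve computes the localization is due to Mazel-Gee \cite{MG}. For $k=0$ and the
Street nerve, a model structure on unmarked $n$-categories is constructed in
\cite{Tho80} ($n=1$), \cite{AM14} ($n=2$) and \cite{OAI} (all $n$). Pavlov
\cite{Pav} models $(\infty,1)$-categories by unmarked $2$-categories. The
$n$-relative categories of \cite{BKn} are ordinary categories with several
distinguished subcategories, and the marked $\infty$-categories of \cite{HL} are
studied for a different, strict, homotopy theory. The equivalences between the
three \emph{targets} are known \cite{BSP,Hau,OR23,Lou}, and we use them. They
give at once the comparison of the nerves of an unmarked gaunt $n$-category of
finite dimension. To our knowledge, it was not known for $k\ge2$ that strict
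$n$-categories with marked cells model $(\infty,k)$-categories. Our proof of
this goes through the cellular nerve and depends on none of these equivalences.

Our functors $U$ are built from a Grothendieck construction, and not from the
barycentric subdivision. We do not know whether $\Ex^2$ itself can be used when
$k\ge1$ and $n\ge2$.

\medbreak

Here is the idea of the proof. Given $i\colon A\to\Rel_n$ and a presheaf $X$ on
$A$, we form the Grothendieck construction $FX$ of the diagram
\[ (a_0\to\dots\to a_p\to X)\longmapsto i(a_0), \]
and we mark its cartesian arrows. As in Thomason's theorem on homotopy colimits
\cite{Tho79}, $LFX$ is the colimit of the $Li(a)$ over $A/X$. The functor $F$
sends a monomorphism to an inclusion having a collar, that is, to an analogue of
a Dwyer map of \cite{Tho80}. The collar is retracted by a \emph{strict}
transformation with marked components. This is why no Gray product is needed and
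why it is enough to mark $1$-cells. Strict pushouts along such inclusions are
pushouts of $(\infty,k)$-categories, so that model structures can be transferred
along the right adjoint $U$ of $F$. Finally, $U$ is compared with the nerve by
Kan's bisimplicial argument for $\Ex$ \cite{Kan}.

\medbreak

We give two applications. The first is the following strictification statement.

\begin{theorem*}
Every weak $(\infty,n)$-category, $1\le n\le\infty$, is the localization of a
gaunt strict $n$-category at a set of $1$-cells.
\end{theorem*}

The second concerns the setting of \cite{AM}, with no marking.

\begin{theorem*}
Each of the three nerves of \cite{AM} is, up to a natural weak equivalence, a
right Quillen equivalence for one and the same proper combinatorial model
structure on $\nCat{n}$, whose weak equivalences are the Thomason equivalences.
\end{theorem*}

\begin{organisation}
Section 1 introduces the functor $L$ and the three nerves. Section 2 shows that
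$L$ preserves pushouts along Dwyer maps. Section 3 gives criteria for a nerve to
compute $L$, and Section 4 applies them to the three nerves. In Section 5 we
construct the adjunction $(F,U)$ and prove the two main theorems. Section 6
contains the applications. An appendix identifies the thin simplices with
truncated orientals, up to weak equivalence. This proves, for saturated
complicial sets, a statement conjectured for complicial spaces by Gepner and
Heine \cite{GH}.
\end{organisation}

\begin{notations}
The term $n$-category, for $n\le\infty$, means small strict $n$-category. It is
\emph{gaunt} if its only strictly invertible cells are the identities. We write
$\tau_n$ for the left adjoint of $\nCat{n}\subset\nCat{\infty}$. As in
\cite{AM}, $\Dn j$ is the $j$-disk, $\On p$ is the $p$-th oriental,
$\Theta_n\subset\Theta=\Theta_\infty$ are Joyal's categories, with objects
$\Delta_p\wr(T_1,\dots,T_p)$, and $N_\Theta$ is the fully faithful nerve
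$\nCat{\infty}\to\pref\Theta$.

For a small category $A$, we write $\pref A$ for the presheaves of sets, $e$ for
the terminal one, and $\PP(A)$ for the $(\infty,1)$-category of presheaves of
spaces. The inclusion $\pref A\subset\PP(A)$ preserves sums, filtered colimits
and pushouts along monomorphisms. Colimits in $\PP(A)$ and in $\CC_k$ are
homotopy colimits.

We fix $0\le k\le\infty$. Unless otherwise stated, $n$ and $m$ satisfy
$\max(k,1)\le n\le m\le\infty$.
\end{notations}

\section{Three nerves of a relative $n$-category}

\begin{paragr}
The morphisms of $\Rel_n$ are the $n$-functors preserving marked cells. This
category is locally presentable. Limits and colimits are computed on the
underlying $n$-categories, the marked cells of a colimit being the composites of
images of marked cells. The inclusion $\Rel_n\subset\Rel_\infty$ preserves them,
and has a left adjoint, still denoted by $\tau_n$.

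We write $C^\flat$ (resp.\ $C^\sharp$) for $C$ with only the identities (resp.\
all $1$-cells) marked. An $n$-category given without a marking is regarded as
$C^\flat$ and called \emph{unmarked}. We put $[l]=\Delta_l^\sharp$.
\end{paragr}

\begin{paragr}\label{par:homotopy}
A \emph{homotopy} is a morphism $C\times[1]\to C'$, that is, a strict natural
transformation with marked components. Morphisms $C\to C'$ and homotopies form
an ordinary category $\Fun(C,C')$. Let $C^{[l]}$ be the relative $n$-category
whose $j$-cells are the morphisms $\Dn j\times[l]\to C$, a $1$-cell being marked
if its $l+1$ components are. Then
\[ \Hom(C'\times[l],C)\simeq\Hom(C',C^{[l]})\simeq N(\Fun(C',C))_l, \]
where $N$ is the usual nerve. In particular, $-\times[1]$ preserves colimits.

A \emph{homotopy equivalence} is a morphism having an inverse up to zigzags of
homotopies. The diagonal $C\to C^{[l]}$ is one, because $[l]$ has an initial
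object. The functor $N\Fun(-,C)$ sends homotopy equivalences to simplicial
homotopy equivalences.
\end{paragr}

\begin{paragr}\label{par:weak}
Let $\CC_\infty\subset\PP(\Theta)$ consist of the complete Segal
$\Theta$-spaces \cite{Rez}, and let $\CC_k\subset\CC_\infty$ consist of those
which invert the maps $T\to\tau_kT$. These are accessible reflective
subcategories of $\PP(\Theta)$. Restriction identifies $\CC_k$ with the complete
Segal $\Theta_k$-spaces. It is also the essential image of the
colimit-preserving functor $\PP(\Theta_k)\to\CC_\infty$ extending the inclusion
of $\Theta_k$. In particular, $\CC_0$ is the $(\infty,1)$-category of spaces.
The nerve $N_\Theta C$ of a gaunt $n$-category lies in $\CC_n$.

By completeness, for $Y$ in $\CC_\infty$, the map $Y(\Dn0)\to Y(\Dn1)$ is the
inclusion of a union of components. Its points are the \emph{invertible}
$1$-cells of $Y$.
\end{paragr}

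\begin{paragr}\label{par:L}
For $C=(C,W)$ in $\Rel_\infty$, let $LC$ be the reflection in $\CC_k$ of the
pushout of
\[ N_\Theta C\longleftarrow\textstyle\coprod_W\Dn1\longrightarrow\coprod_W\Dn0 \]
in $\PP(\Theta)$. Thus, for $Y$ in $\CC_k$, the space $\Map(LC,Y)$ is the union
of the components of $\Map(N_\Theta C,Y)$ formed by the maps which invert $W$.
In particular, $L(C^\flat)\to LC$ is an epimorphism. A \emph{$k$-equivalence} is
a morphism inverted by $L$. For $k=0$, the space $LC$ is the homotopy type of
the category $\Theta/C$, whatever $W$ is.
\end{paragr}

\begin{paragr}\label{par:nerve}
A functor $i\colon A\to\Rel_\infty$, with $A$ small, defines a nerve
$N_i\colon\Rel_\infty\to\pref A$ by $N_i(C)(a)=\Hom(ia,C)$. It also defines a
\emph{realization} $\ell_i\colon\PP(A)\to\CC_k$, the colimit-preserving functor
such that $\ell_i(a)=L(ia)$. The maps of $\pref A$ inverted by $\ell_i$ are the
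\emph{$i$-equivalences}. There is a natural map
\[ c_i(C)\colon\ \ell_iN_iC=\colim_{ia\to C}L(ia)\longrightarrow LC. \]
\end{paragr}

\begin{paragr}\label{par:rezk}
For $i\colon A\to\nCat{m}$, let $i_\Delta\colon A\times\cD\to\Rel_m$ send
$(a,\Delta_l)$ to $ia\times[l]$. Its nerve sends $C$ to the simplicial presheaf
$a\mapsto N\Fun(ia,C)$. If $C$ is unmarked, this is the discrete presheaf
$N_iC$. The \emph{cellular nerve} of a relative $n$-category is obtained in this
way from $\Theta_n\subset\nCat{n}$. The \emph{$n$-simplicial nerve} is obtained
from the functor
\[ w\colon\cD^n\to\nCat{n},\qquad
(\Delta_{p_1},\dots,\Delta_{p_n})\mapsto\Delta_{p_1}\wr\dots\wr\Delta_{p_n}. \]
\end{paragr}

\begin{paragr}\label{par:street}
A \emph{stratified set} is a simplicial set with a set of \emph{thin} simplices
of positive dimension, containing the degenerate ones. We write $\Delta^p$ for
the simplex with no other thin simplex, $\Delta^p_t$ for the same with its top
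simplex thin, and $\Delta^p_\sharp$ for the same with all simplices of positive
dimension thin. Let $\tD$ be the full subcategory of the category $\Strat$ of
stratified sets on the $\Delta^p$ and $\Delta^p_t$. Then $\Strat$ is a
reflective subcategory of $\pref{\tD}$. The reflection $\rho$ replaces
$X(\Delta^p_t)$ by its image in $X(\Delta^p)$, and it preserves monomorphisms
and finite products.

The $p$-category $\On p$ has exactly one non-identity $p$-cell, its top cell.
The orientals extend to a functor $s\colon\tD\to\Rel_\infty$ with
\[ s(\Delta^p)=\On p,\qquad s(\Delta^1_t)=[1],\qquad
s(\Delta^p_t)=\tau_{p-1}\On p\quad(p\ge2). \]
Its nerve $N_s$ is the \emph{Street nerve} of the introduction. On unmarked
$\infty$-categories, it is the stratified nerve of Roberts and Street.
\end{paragr}

\section{Dwyer maps}

A \emph{cosieve} of a relative $\infty$-category is a full subcategory, with the
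induced marking, which contains the target of every $1$-cell whose source it
contains. \emph{Sieves} are defined dually.

\begin{proposition}\label{prop:L}
\leavevmode
\begin{enumerate}
\item The functor $L$ preserves filtered colimits.
\item If every object of $C$ lies in one of two cosieves $V$ and $V'$, then $LC$
is the pushout of $LV$ and $LV'$ over $L(V\cap V')$.
\item The projection $C\times[1]\to C$ is a $k$-equivalence. Hence so is every
homotopy equivalence.
\end{enumerate}
\end{proposition}

\begin{proof}
(\emph a) Both $N_\Theta C$ and $W$ commute with filtered colimits.

(\emph b) Every object of $T\in\Theta$ is the target of a $1$-cell from the
first object. So every $T\to C$ factors through $V$ or $V'$, and $N_\Theta C$ is
the union of $N_\Theta V$ and $N_\Theta V'$, whose intersection is
$N_\Theta(V\cap V')$. This is a pushout in $\PP(\Theta)$. As every marked cell
lies in $V$ or in $V'$, the universal property of \ref{par:L} gives the result.

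(\emph c) Let $Y\in\CC_k$. For $X\in\PP(\Theta)$, let $\Map'(X\times\Dn1,Y)$ be
the space of maps which invert $\{x\}\times\Dn1$ for every $x\in X(\Dn0)$. We
claim that
\[ \Map(X,Y)\to\Map'(X\times\Dn1,Y) \]
is an equivalence. Both sides send colimits in $X$ to limits, so we may take
$X=T=\Delta_p\wr(T_1,\dots,T_p)$. For $0\le q\le p$, let $S_q$ be the full
subcategory of $T\times\Dn1$ on the objects
$(0,0),\dots,(q,0),(q,1),\dots,(p,1)$. Then
\[ S_q\simeq\Delta_{p+1}\wr(T_1,\dots,T_q,\Dn0,T_{q+1},\dots,T_p). \]
Any functor from an object of $\Theta$ to $T\times\Dn1$ factors through some
$S_q$, since its objects form a chain in $\Delta_p\times\Delta_1$. Moreover
$(S_0\cup\dots\cup S_q)\cap S_{q+1}=S_q\cap S_{q+1}$, and this projects
isomorphically onto $T$. Therefore
\[ \Map(T\times\Dn1,Y)\simeq Y(S_0)\times_{Y(T)}\dots\times_{Y(T)}Y(S_p). \]
By the Segal condition and \ref{par:weak}, the projection $S_q\to T$ identifies
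$Y(T)$ with the subspace of $Y(S_q)$ where the edge $(q,0)\to(q,1)$ is
invertible. The claim follows.

Now take $X=N_\Theta C$. The marked cells of $C\times[1]$ are the composites of
the edges $\{x\}\times[1]$ and of the marked cells of the two copies of $C$. So
the claim gives $\Map(LC,Y)\simeq\Map(L(C\times[1]),Y)$.
\end{proof}

\begin{paragr}
A morphism $K\to E$ of $\Rel_\infty$ is \emph{flat} if $L$ sends every pushout
square along it to a pushout square. This is a form of the notion of
$\mathcal W$-cofibration studied in \cite[\S1]{AM14}. Flat morphisms are stable
under cobase change, retracts and, by Proposition \ref{prop:L}(\emph a),
transfinite composition.

Let $\Lambda$ be the poset $0\to1\leftarrow2$, with all arrows marked. Given
$E\to\Lambda$, we write $E_0$, $E_{01}$, etc., for the inverse images of
$\{0\}$, $\{0,1\}$, etc. We call $K\to E$ a \emph{Dwyer map} if there are:
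\begin{itemize}
\item a morphism $E\to\Lambda$ such that $K\to E$ is an isomorphism onto $E_0$;
\item a retraction $r\colon E_{01}\to E_0$, and a homotopy from $r$ to the
identity of $E_{01}$ which is constant on $E_0$.
\end{itemize}
The definition and the next proof are adapted from Thomason
\cite[\S4]{Tho80}.
\end{paragr}

\begin{proposition}\label{prop:dwyer}
Dwyer maps are flat.
\end{proposition}

\begin{proof}
The functor $\Rel_\infty/[1]\to\Rel_\infty$ taking the fibre over $1$ has a
right adjoint. It adjoins to $C$ an object $0$ with $\Homi(0,x)=\Dn0$ for all
$x$, the new $1$-cells being marked. So this functor preserves colimits, and
dually so does the fibre over $0$. Each of the subsets $\{0\}$, $\{1\}$,
$\{0,1\}$ and $\{1,2\}$ is a fibre of a morphism $\Lambda\to[1]$. Hence inverse
images of these subsets commute with colimits.

Let $K\to E$ be a Dwyer map and let $E'=K'\amalg_KE$. Map $E'$ to $\Lambda$ by
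sending $K'$ to $0$. We get
\[ E'_0=K',\qquad E'_1=E_1,\qquad E'_{12}=E_{12},\qquad
E'_{01}=K'\amalg_KE_{01}. \]
Since $-\times[1]$ preserves pushouts, the retraction and the homotopy extend to
$E'_{01}$. So $LK\to LE_{01}$ and $LK'\to LE'_{01}$ are equivalences. By
Proposition \ref{prop:L}(\emph b),
\[ LE\simeq LE_{01}\amalg_{LE_1}LE_{12},\qquad
LE'\simeq LE'_{01}\amalg_{LE_1}LE_{12}. \]
Therefore $LE'\simeq LE'_{01}\amalg_{LE_{01}}LE\simeq LK'\amalg_{LK}LE$.
\end{proof}

\section{Criteria for comparing nerves}

\begin{paragr}\label{par:adm}
We say that $i\colon A\to\Rel_\infty$ is \emph{correct on $C$} if $c_i(C)$ is an
equivalence. A functor $i\colon A\to\Rel_m$ is \emph{admissible} (for $\Rel_m$)
if:
\begin{itemize}
\item[(N)] it is correct on every object of $\Rel_m$;
\item[(I)] there is a monomorphism $e\amalg e\to J$ in $\pref A$ such that
$X\times J\to X$ is an $i$-equivalence for every $X$ in $\pref A$.
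\end{itemize}
Under (I), maps which are $J$-homotopic have homotopic realizations.
\end{paragr}

The next lemma is a directed version of the argument of
\cite[Proposition 4.13]{AM}. It will matter that it holds for all presheaves,
and not only for nerves.

\begin{lemma}\label{lem:G}
Let $g\colon G\subset\Rel_\infty$ be a small full subcategory, and let
$i\colon A\to G$ be correct on every object of $G$. Then the natural map
$\ell_i(i^*Y)\to\ell_g(Y)$ is an equivalence for every $Y$ in $\PP(G)$. In
particular, $i$ and $g$ are correct on the same relative $\infty$-categories.
\end{lemma}

\begin{proof}
The map is the image under $\ell_g$ of the counit $i_!i^*Y\to Y$. Both sides
preserve colimits in $Y$. If $Y$ is represented by an object $C$ of $G$, the map
is $c_i(C)$. This proves the first assertion. For any $C$, the map $c_i(C)$ is
the composite of this map, for $Y=N_gC$, with $c_g(C)$.
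\end{proof}

Let $\beta\colon\Theta_m^+\subset\Rel_m$ be the full subcategory of the objects
of $\Theta_m$ equipped with an arbitrary marking.

\begin{lemma}\label{lem:beta}
The inclusion of $\Theta_m$ is correct on all unmarked $m$-categories, and
$\beta$ is admissible.
\end{lemma}

\begin{proof}
By definition, $L(C^\flat)$ is the colimit of the $LT$ over $\Theta/C$. If $C$
is an $m$-category, the inclusion $\Theta_m/C\to\Theta/C$ has the left adjoint
$\tau_m$, so it is cofinal. This proves the first assertion.

For $C$ in $\Rel_m$, the forgetful functor $\Theta^+_m/C\to\Theta_m/C$ has a
left adjoint, $T\mapsto T^\flat$. So $L(C^\flat)$ is also the colimit of the
$L(b^\flat)$ over $b\in\Theta_m^+/C$. Hence $\Map(\ell_\beta N_\beta C,Y)$ is
the subspace of $\Map(L(C^\flat),Y)$ of the maps which invert the marked cells
of every $b\to C$. Since $[1]$ lies in $\Theta_m^+$, this is $\Map(LC,Y)$. This
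proves (N).

For (I), let $J$ be represented by $[1]$. The functors $\ell_\beta(X\times J)$
and $\ell_\beta X$ preserve colimits in $X\in\PP(\Theta_m^+)$. For $X=b$, the
projection is $N_\beta(b\times[1])\to N_\beta b$. It is a $\beta$-equivalence by
(N) and Proposition \ref{prop:L}(\emph c).
\end{proof}

\begin{theorem}\label{thm:criterion}
Let $i\colon A\to\Rel_m$ be a functor.
\begin{enumerate}
\item Condition {\rm(N)} holds if and only if $i$ is correct on the objects of
$\Theta_m^+$ and on the $ia$.
\item Suppose that the $ia$ are unmarked. Then $i$ is correct on all unmarked
$m$-categories if and only if it is correct on the objects of $\Theta_m$ and on
the $ia$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $G$ be the full subcategory on the objects listed. Apply Lemma \ref{lem:G}
to $i$, and to the inclusion of $\Theta_m^+$ (resp.\ $\Theta_m$) in $G$, and
conclude by Lemma \ref{lem:beta}.
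\end{proof}

For $\cD\subset\nCat{1}$, the following is Mazel-Gee's theorem on the Rezk nerve
\cite{MG}. A short proof of that case is given in \cite{AC}.

\begin{proposition}\label{prop:rezk}
If $i\colon A\to\nCat{m}$ is correct on all unmarked $m$-categories, then
$i_\Delta$ is admissible.
\end{proposition}

\begin{proof}
The projections $L(ia\times[l])\to L(ia)$ are equivalences. So, for a simplicial
presheaf $X$ on $A$,
\[ \ell_{i_\Delta}X\simeq\ell_i\big(\colim_{l\in\cD^\op}X_l\big)
\simeq\colim_{l\in\cD^\op}\ell_iX_l . \]
Thus $\ell_{i_\Delta}$ inverts the objectwise simplicial weak equivalences, and
(I) holds with $J$ the simplicial interval.

For $X=N_{i_\Delta}C$, we have $X_l=N_i(C^{[l]})$. By hypothesis,
$\ell_{i_\Delta}X$ is therefore
\[ Z=\colim_{l\in\cD^\op}L\big((C^{[l]})^\flat\big). \]
By \ref{par:homotopy} and Proposition \ref{prop:L}(\emph c), we have
$\colim_lL(C^{[l]})\simeq LC$. The resulting map $u\colon Z\to LC$ identifies
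$\Map(LC,Y)$ with the space of maps $Z\to Y$ which invert the marked cells of
all the $C^{[l]}$.

Every map $Z\to Y$ has this property. Indeed, the $1$-cells of the $C^{[l]}$
form the simplicial set $N\Fun(\Dn1,C)$, and $Z\to Y$ induces a map from its
homotopy type to $Y(\Dn1)$. A marked $1$-cell of $C^{[l]}$ is a simplex whose
first vertex is a marked cell $f\colon x\to y$ of $C$. This vertex is joined to
$1_x$ by the homotopy with components $(1_x,f)$. As the invertible cells form a
union of components of $Y(\Dn1)$, the assertion follows.

So $u$ is an equivalence. Both $u$ and $c_{i_\Delta}(C)$ are maps under
$L(C^\flat)$, the term $l=0$ of the colimit. Since $L(C^\flat)\to LC$ is an
epimorphism, $c_{i_\Delta}(C)u^{-1}$ is homotopic to the identity. This proves
(N).
\end{proof}

\section{Comparison of the three nerves}

\begin{theorem}\label{thm:cell}
The functors defining the cellular nerve and, for $n$ finite, the
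$n$-simplicial nerve are admissible for $\Rel_n$. For $k=n$, their realizations
invert exactly the weak equivalences of complete Segal $\Theta_n$-spaces and of
$n$-fold complete Segal spaces. For $k<n$, they invert those of the left
Bousfield localizations whose local objects are the objects of $\CC_k$.
\end{theorem}

\begin{proof}
For the cellular nerve, apply Lemma \ref{lem:beta} and Proposition
\ref{prop:rezk}. The realization is the reflection $\PP(\Theta_n)\to\CC_k$.

By \cite{Hau} (see also \cite{BSP}), restriction along $w\colon\cD^n\to\Theta_n$
is an equivalence from $\CC_n$ onto the full subcategory of $\PP(\cD^n)$ of
$n$-fold complete Segal spaces. For $k=n$, its left adjoint is $\ell_w$, so the
counit $\ell_ww^*Y\to Y$ is an equivalence for $Y\in\CC_n$. Take $Y=N_\Theta T$
with $T\in\Theta_n$: we find that $w$ is correct on $\Theta_n$, which contains
the values of $w$. This remains true for $k<n$, by applying the reflection
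$\CC_n\to\CC_k$. Theorem \ref{thm:criterion}(\emph b) shows that $w$ is correct
on all unmarked $n$-categories, and Proposition \ref{prop:rezk} applies. The
description of the weak equivalences follows from that of $\ell_w$ as a left
adjoint.
\end{proof}

\begin{remark}
Let $i$ be the inclusion of a small full subcategory of $\nCat{m}$ such that
every object of $\Theta_m$ is a retract of one of its objects. Then $i$ is
correct on its own values, hence on their retracts, so $i_\Delta$ is admissible.
For $m=\infty$, this applies to the Gray cubes and to the orientals, with all
$\infty$-functors between them \cite{Cam,GH}.
\end{remark}

For the Street nerve, we rely on the following results. A stratified set is
\emph{$k$-trivial} if its simplices of dimension $>k$ are thin.

\begin{paragr}\label{par:facts}
\leavevmode
\begin{itemize}
\item[(S1)] For $0\le k\le\infty$, the category $\Strat$ has a cartesian model
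structure whose cofibrations are the monomorphisms and whose fibrant objects are
the $k$-trivial saturated complicial sets. We call its weak equivalences
\emph{$k$-complicial equivalences}. It is the left Bousfield localization of the
structure for $k=\infty$ at the maps $\Delta^p\to\Delta^p_t$, $p>k$. For $X$
fibrant, $\Hom(K\times\Delta^\bullet_\sharp,X)$ is a mapping space. The largest
$k$-trivial stratified subset of a saturated complicial set is again one. See
\cite{Ver2}, \cite{OR20} and \cite[\S2.2]{Lou}.

\item[(S2)] For $0\le k\le\infty$, the functor $\Phi_k$ given by
\[ \Phi_k(X)(T)_l=\Hom(N_sT\times\Delta^l_\sharp,X),\qquad T\in\Theta_k, \]
is a right Quillen equivalence from this structure to complete Segal
$\Theta_k$-spaces, with the projective cofibrations. The adjunction is due to
Ozornova and Rovelli \cite{OR23} and the equivalence to Loubaton
\cite[Chapter 3]{Lou}.

\item[(S3)] The functor $N_s$ is fully faithful on unmarked $\infty$-categories
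\cite{Ver1}. If $C$ is gaunt and of finite dimension, its only weakly invertible
cells are the identities, and so $N_sC$ is a saturated complicial set
\cite{LouK}.

\item[(S4)] The map $\Delta^p\to N_s\On p$ is an $\infty$-complicial equivalence
\cite{Mae}.
\end{itemize}
Let $\lambda\colon\Strat\to\CC_k$ be the functor $\Strat\to\CC_\infty$ derived
from $\Phi_\infty$, followed by the reflection in $\CC_k$. By Lemma
\ref{lem:A1}, it is the localization at the $k$-complicial equivalences.
\end{paragr}

\begin{theorem}\label{thm:street}
The functor $s$ is admissible for $\Rel_\infty$, and $\ell_s\simeq\lambda\rho$
on $\pref{\tD}$. In particular, $\lambda N_sC\simeq LC$, naturally in the
relative $\infty$-category $C$.
\end{theorem}

\begin{proof}
Let $s'$ be the functor obtained from $s$ by putting $s'(\Delta^1_t)=\Dn0$. Its
values are unmarked, gaunt and of finite dimension. The map $s\to s'$ is an
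objectwise $k$-equivalence, and the two nerves agree on unmarked
$\infty$-categories. By Proposition \ref{prop:thin} and Lemma
\ref{lem:A1}(\emph c), we have equivalences
\[ \lambda(a)\simeq\lambda N_s(s'a)\simeq L(s'a)\simeq L(sa), \]
natural in $a\in\tD$. They give a natural map
\[ \gamma_X\colon\ \ell_sX\simeq\colim_{a\to X}\lambda(a)\longrightarrow\lambda\rho X, \]
which is an equivalence when $X$ is representable. Both sides preserve the
initial object, pushouts along monomorphisms and transfinite composites of
monomorphisms. Every presheaf on $\tD$ is built from $\varnothing$ by attaching
cells along the maps $\partial\Delta^p\to\Delta^p$ and $\Delta^p\to\Delta^p_t$
\cite{OR20}, and $\partial\Delta^p$ is built from simplices of lower dimension.
By induction, $\gamma_X$ is an equivalence for all $X$. Condition (I) follows,
with $J=\Delta^1_t$, because $\rho$ preserves products and the model structure
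is cartesian.

If $C$ is unmarked, gaunt and of finite dimension, naturality shows that
$c_{s'}(C)$ is the composite of $\gamma_{N_sC}$ with the equivalence
$\lambda N_sC\simeq LC$ of Lemma \ref{lem:A1}(\emph c). By Theorem
\ref{thm:criterion}(\emph b), $s'$ is correct on all unmarked
$\infty$-categories, and hence so is $s$.

Finally, for any $C$, the presheaf $N_sC$ is obtained from $N_s(C^\flat)$ by
attaching $\Delta^1\to\Delta^1_t$ along each marked non-identity edge. So
$\ell_sN_sC$ is obtained from $L(C^\flat)$ by attaching $L\Dn1\to L\Dn0$ along
these edges. By the definition of $L$, the map $c_s(C)$ is an equivalence.
\end{proof}

\section{From nerves to Quillen equivalences}

\begin{paragr}\label{par:F}
Let $i\colon A\to\Rel_n$ be a functor and $X$ a presheaf on $A$. Let $\Sigma X$
be the category of simplices of the nerve of $A/X$. Its objects are the chains
\[ \sigma=(a_0\to\dots\to a_p\to X). \]
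A morphism $\varphi\colon\sigma'\to\sigma$ is a map $\Delta_q\to\Delta_p$ such
that $\sigma'=\sigma\varphi$. It determines an arrow
$a_0\to a_{\varphi(0)}=a'_0$, and thus a morphism
$\varphi^*\colon ia_0\to ia'_0$.

We define a relative $n$-category $FX$. Its objects are the pairs $(\sigma,x)$,
with $x$ an object of $ia_0$, and
\[ \Homi_{FX}\big((\sigma',x'),(\sigma,x)\big)
=\coprod_{\varphi\colon\sigma'\to\sigma}\Homi_{ia'_0}(x',\varphi^*x). \]
Composition is given by $(\varphi,f)(\psi,g)=(\varphi\psi,\psi^*(f)*_0g)$. A
$1$-cell $(\varphi,f)$ is marked if $f$ is. This is functorial in $X$ and in
$i$.

If $X=a$ is representable, a chain $\sigma$ gives a morphism
$u_\sigma\colon ia_0\to ia$. The formulas $(\sigma,x)\mapsto u_\sigma x$ and
$(\varphi,f)\mapsto u_{\sigma'}f$ define a morphism $\eps_a\colon Fa\to ia$,
natural in $a$.
\end{paragr}

\begin{proposition}\label{prop:F}
\leavevmode
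\begin{enumerate}
\item The morphism $\eps_a$ is a homotopy equivalence.
\item The functor $F\colon\pref A\to\Rel_n$ preserves colimits, and
$LF\simeq\ell_i$.
\item The functor $F$ sends monomorphisms to Dwyer maps.
\end{enumerate}
\end{proposition}

\begin{proof}
(\emph a) The fibre over the chain $(a)$ of length $0$, given by the identity of
$a$, is a section $z\colon ia\to Fa$ of $\eps_a$. Let $\sigma^+$ be the chain
$\sigma$ with this identity appended as last vertex. Extend morphisms to
$\varphi^+$ by preserving the new vertex, and define $t\colon Fa\to Fa$ by
$t(\sigma,x)=(\sigma^+,x)$ and $t(\varphi,f)=(\varphi^+,f)$. The inclusions
$\delta\colon\sigma\to\sigma^+$ and $\kappa\colon(a)\to\sigma^+$ satisfy
$\delta^*=1$ and $\kappa^*=u_\sigma$. They give marked cells
\[ (\sigma,x)\xrightarrow{(\delta,1)}(\sigma^+,x)
\xleftarrow{(\kappa,1)}((a),u_\sigma x). \]
These are natural. For a cell $(\varphi,f)$ of any dimension, both composites in
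the naturality square are $(\delta\varphi,f)$ in the first case, and
$(\kappa,u_{\sigma'}f)$ in the second. We obtain homotopies
$1\Rightarrow t\Leftarrow z\eps_a$.

(\emph b) Sending a chain to its last term defines a functor $Fe\to A$, and $FX$
is the pullback along it of the discrete fibration $A/X\to A$. Let $T\in\Theta$.
As $\tau_1T$ has a terminal object, a lift to $FX$ of $v\colon T\to Fe$ amounts
to an element of $X(a_v)$, where $a_v$ is the image in $A$ of the last object of
$T$. So
\[ N_\Theta(FX)(T)\simeq\coprod_{v\colon T\to Fe}X(a_v), \]
naturally in $X$. The marked $1$-cells of $FX$ are those lying over marked
$1$-cells of $Fe$. Hence $N_\Theta F$ and the set of marked cells preserve
colimits in $X$. As $N_\Theta$ is fully faithful, $F$ preserves colimits.

Moreover, $X$ is the colimit in $\PP(A)$ of the representables over it. The same
formula shows that $N_\Theta FX$ is the colimit in $\PP(\Theta)$ of the
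$N_\Theta Fa$ over $A/X$, and that every marked cell of $FX$ comes from a marked
cell of some $Fa$. By \ref{par:L} and (\emph a),
\[ LFX\simeq\colim_{a\to X}LFa\simeq\colim_{a\to X}L(ia)=\ell_iX. \]

(\emph c) Let $X\subset X'$. Define $FX'\to\Lambda$ by sending $(\sigma,x)$ to
$0$ if all the vertices of $\sigma$ lie in $A/X$, to $2$ if none does, and to
$1$ otherwise. This is a functor, and its fibre over $0$ is $FX$. Since $A/X$ is
a sieve of $A/X'$, the vertices of $\sigma$ lying in $A/X$ form an initial
segment $\sigma_X$. Over $\{0,1\}$, this segment is non-empty, so it starts with
$a_0$. Any $\varphi\colon\sigma'\to\sigma$ restricts to
$\varphi_X\colon\sigma'_X\to\sigma_X$, with $\varphi_X^*=\varphi^*$. Thus
$r(\sigma,x)=(\sigma_X,x)$ and $r(\varphi,f)=(\varphi_X,f)$ define a retraction
onto $FX$. The inclusions $\sigma_X\to\sigma$, paired with identities, form a
homotopy from $r$ to the identity which is constant on $FX$.
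\end{proof}

By (\emph b), $F$ has a right adjoint $U$, given by $U(C)(a)=\Hom(Fa,C)$. The
morphisms $\eps_a$ induce a natural map $\nu\colon N_i\to U$. By construction,
$L$ sends the composite
\[ FN_iC\xrightarrow{F\nu}FUC\longrightarrow C \]
to $c_i(C)$.

\begin{proposition}\label{prop:kan}
If $i\colon A\to\Rel_n$ is admissible, then $\nu\colon N_iC\to UC$ is an
$i$-equivalence and the counit $FUC\to C$ is a $k$-equivalence, for every $C$ in
$\Rel_n$.
\end{proposition}

\begin{proof}
By (N), the functor $\ell_iN_i$ inverts homotopy equivalences. Let us show that
$\ell_iU$ does too. Let $e_0,e_1\subset J$ be the two points given by (I). The
sieve $Fe_0\subset FJ$ is disjoint from $Fe_1$, so there is a morphism
$FJ\to[1]$ sending $Fe_0$ to $0$ and $Fe_1$ to $1$. Its adjoint $J\to U[1]$
sends the two points to the two endpoints. As $U$ preserves products, it
therefore sends homotopies to $J$-homotopies, as required.

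Consider now the map of simplicial objects
$\nu\colon N_i(C^{[\bullet]})\to U(C^{[\bullet]})$ of $\pref A$. Its value at
$a$ is $N\Fun(ia,C)\to N\Fun(Fa,C)$, a weak equivalence by Proposition
\ref{prop:F}(\emph a). So it induces an equivalence on colimits in $\PP(A)$, and
hence an equivalence
\[ \colim_{l\in\cD^\op}\ell_iN_i(C^{[l]})\longrightarrow
\colim_{l\in\cD^\op}\ell_iU(C^{[l]}). \]
Since the diagonals $C\to C^{[l]}$ are homotopy equivalences, these colimits are
$\ell_iN_iC$ and $\ell_iUC$. This proves the first assertion. The second follows
from (N), from $LF\simeq\ell_i$ and from two-out-of-three.
\end{proof}

\begin{paragr}\label{par:smith}
We use the following form of Smith's theorem \cite[\S A.2.6]{HTT}. Let
$\mathcal M$ be a locally presentable category, and $\mathcal W$ the class of
maps inverted by a functor $\ell\colon\mathcal M\to\CC_k$ preserving filtered
colimits. This class is accessible \cite[Proposition 5.4.6.6]{HTT}. Let $I$ be a
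set of maps such that $\ell$ preserves pushouts along the maps of $I$, and such
that the maps with the right lifting property against $I$ lie in $\mathcal W$.
Then $\mathcal M$ has a left proper combinatorial model structure with weak
equivalences $\mathcal W$ and generating cofibrations $I$.
\end{paragr}

\begin{theorem}\label{thm:model}
Let $i\colon A\to\Rel_n$ be admissible.
\begin{enumerate}
\item The monomorphisms and the $i$-equivalences are the cofibrations and the
weak equivalences of a combinatorial model structure on $\pref A$.
\item The category $\Rel_n$ has a left proper combinatorial model structure
whose weak equivalences are the $k$-equivalences and whose fibrations are the
maps sent by $U$ to fibrations. Its cofibrations are flat.
\item The adjunction $(F,U)$ is a Quillen equivalence, and $\nu\colon N_i\to U$
is an objectwise weak equivalence.
\end{enumerate}
\end{theorem}

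\begin{proof}
(\emph a) The monomorphisms are generated by a set
\cite[Proposition 1.2.27]{Cis}, and $\ell_i$ preserves pushouts along them. A
map with the right lifting property against them is a $J$-homotopy equivalence,
hence an $i$-equivalence. So \ref{par:smith} applies.

(\emph b) By Propositions \ref{prop:F}(\emph b) and \ref{prop:kan}, we have
$\ell_iU\simeq L$. So the $k$-equivalences are exactly the maps sent by $U$ to
weak equivalences. If $f$ is a trivial cofibration of $\pref A$, then $Ff$ is a
$k$-equivalence, and it is flat by Propositions \ref{prop:F}(\emph c) and
\ref{prop:dwyer}. Its cobase changes are therefore $k$-equivalences, and so are
their transfinite composites. Kan's transfer theorem
\cite[Theorem 11.3.2]{Hir} now gives the model structure. The cofibrations are
generated by Dwyer maps, so they are flat. This implies left properness.

(\emph c) The functor $F$ preserves and reflects weak equivalences, and the
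counit is a weak equivalence. Hence $FX\to C$ is a weak equivalence if and only
if its adjoint $X\to UC$ is. The assertion on $\nu$ is Proposition
\ref{prop:kan}.
\end{proof}

\begin{corollary}\label{cor:loc}
The functor $L\colon\Rel_n\to\CC_k$ exhibits $\CC_k$ as the localization of
$\Rel_n$ at the $k$-equivalences.
\end{corollary}

\begin{proof}
Apply the theorem to the cellular nerve. The functor $F$ induces an equivalence
between the localizations, and $LF$ is the realization of simplicial presheaves
on $\Theta_n$. This realization is a localization, being the composite of the
localization functor to $\PP(\Theta_n)$ and of the reflection in $\CC_k$.
\end{proof}

\begin{remark}\label{rem:converse}
Admissibility is necessary for the conclusions of Theorem \ref{thm:model}.
Indeed, (\emph a) implies (I), with $J$ the subobject classifier. By (\emph b)
and (\emph c), the counit $FUC\to C$ and $F\nu$ are weak equivalences for all
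$C$, which is (N).
\end{remark}

The values of $s$ are not $n$-categories when $n$ is finite. We do not know
whether $\On p\to\tau_n\On p$ is always an $n$-equivalence, so we cannot simply
truncate them. Instead, we truncate a cellular resolution.

\begin{proposition}\label{prop:trunc}
Let $i\colon A\to\Rel_m$ be admissible for $\Rel_m$. There are a functor
$j\colon A\to\Rel_n$, admissible for $\Rel_n$, and a natural map $j\to\tau_ni$,
such that $\ell_j\simeq\ell_i$ and such that the induced map $N_iC\to N_jC$ is
an $i$-equivalence for every $C$ in $\Rel_n$.
\end{proposition}

\begin{proof}
Put $\beta'=\tau_n\beta\colon\Theta_m^+\to\Rel_n$. Since $k\le n$, the map
$\beta\to\beta'$ is an objectwise $k$-equivalence, and the two nerves agree on
$\Rel_n$. By Lemma \ref{lem:beta}, $\beta'$ is admissible for $\Rel_n$. Let
$(F_\beta,U_\beta)$ and $(F',U')$ be the adjunctions associated with $\beta$ and
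$\beta'$. For $E$ in $\Rel_m$, put $QE=F'N_\beta E$. There is a natural
commutative square
\[
\begin{array}{ccc}
F_\beta N_\beta E&\longrightarrow&E\\
\big\downarrow&&\big\downarrow\\
QE&\longrightarrow&\tau_nE\,.
\end{array}
\]
The top map is a $k$-equivalence by Lemma \ref{lem:beta}, and so is the left one
by Proposition \ref{prop:F}(\emph b). Let $j=Qi$. Then $Lj\simeq Li$, so that
$\ell_j\simeq\ell_i$ and $j$ satisfies (I).

Let $G$ be the full subcategory of $\Rel_m$ on $\Theta_m^+$ and the $ia$, and
let $C\in\Rel_n$. Define a presheaf $Y$ on $G$ by $Y(E)=\Hom(QE,C)$. The bottom
map of the square induces $\theta\colon N_gC\to Y$. Since $\beta$ is fully
faithful, $\beta^*\theta$ is $\nu\colon N_{\beta'}C\to U'C$, which is a
$\beta$-equivalence by Proposition \ref{prop:kan}. Apply Lemma \ref{lem:G} first
to $\beta$ and then to $i$. We find that $\ell_g\theta$ is an equivalence, and
then that $i^*\theta\colon N_iC\to N_jC$ is an $i$-equivalence. By the square,
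$c_j(C)\circ\ell_j(i^*\theta)$ is identified with $c_i(C)$. So $j$ satisfies
(N).
\end{proof}

\begin{theorem}\label{thm:main}
The two main theorems stated in the introduction hold, the Street nerve being
regarded as a functor to $\pref{\tD}$, whose weak equivalences are the maps sent
by $\rho$ to $k$-complicial equivalences.
\end{theorem}

\begin{proof}
The first is the conjunction of Theorems \ref{thm:cell} and \ref{thm:street} and
of Corollary \ref{cor:loc}. For the second, apply Theorem \ref{thm:model} to the
functors of Theorem \ref{thm:cell}, and to the functor $j$ that Proposition
\ref{prop:trunc} associates with $s$. For $n=\infty$, one can use $s$ itself.

To obtain a single structure, let $I$ be the union of sets of generating
cofibrations of the three structures. These maps are flat. A map with the right
lifting property against $I$ is a trivial fibration of each structure, hence a
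$k$-equivalence. By \ref{par:smith}, we get a model structure with the same weak
equivalences and more cofibrations. The three functors $F$ are still left
Quillen equivalences for it.
\end{proof}

\section{Two applications}

\begin{theorem}
Let $1\le n\le\infty$. Every object of $\CC_n$ is equivalent to $L(C,W)$, for
$k=n$, where $C$ is a gaunt $n$-category and $W$ is a set of $1$-cells of $C$.
\end{theorem}

\begin{proof}
Represent the object by a simplicial presheaf $X$ on $\Theta_n$, and take
$(C,W)=FX$, where $F$ is associated with the cellular nerve. By Proposition
\ref{prop:F}(\emph b), $LFX$ is the given object. The category $\Sigma X$ has no
isomorphisms other than identities, and the $n$-categories $T\times\Delta_l$ are
gaunt. So an invertible cell $(\varphi,f)$ of $FX$ is an identity.
\end{proof}

We now take $k=0$ and return to the three nerves of \cite{AM}. They are
associated with the functors
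\[ \mathcal O\colon\cD\to\nCat{\infty},\qquad \Theta_n\subset\nCat{n},\qquad
w\colon\cD^n\to\nCat{n}\quad(n<\infty). \]
The categories $A=\cD$, $\Theta_n$, $\cD^n$ are totally aspherical test
categories (see \cite{CM} for $\Theta_n$). So $\pref A$ has a proper
combinatorial model structure whose cofibrations are the monomorphisms and whose
weak equivalences are detected by the homotopy type of $A/X$
\cite[Chapter 4]{Cis}.

\begin{theorem}
Let $1\le n\le\infty$ and let $N_i\colon\nCat{n}\to\pref A$ be one of these
nerves. There is an objectwise weak equivalence $N_i\to U$, where $U$ is a right
adjoint which creates a proper combinatorial model structure on $\nCat{n}$ and
is a right Quillen equivalence. The weak equivalences are the Thomason
equivalences. There is a single proper combinatorial model structure on
$\nCat{n}$ for which the three functors $U$, and also the functor $\Ex^2N$ of
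\cite{OAI}, are right Quillen equivalences.
\end{theorem}

\begin{proof}
For $k=0$, neither $L$ nor $N_i$ depends on the marking. The objects of $\Theta$
and the orientals are contractible, and $A/C$ has the homotopy type $LC$, by
\cite[Theorems 5.6 and 5.8]{AM}. Hence $\ell_iX$ is the homotopy type of $A/X$.
Moreover, $c_i(C)$ is a map between contractible spaces for the objects $C$
listed in Theorem \ref{thm:criterion}(\emph a). So (N) holds. By total
asphericity, (I) holds with $J$ represented by $\Delta_1$, $\Dn1$ and
$(\Delta_1,\Delta_0,\dots,\Delta_0)$ respectively. For the orientals and $n$
finite, we replace $i$ by the functor $j$ of Proposition \ref{prop:trunc}.

Identify $\nCat{n}$ with the full subcategory of $\Rel_n$ of the $C^\sharp$. It
is closed under limits and colimits, and $C\mapsto C^\sharp$ is left adjoint to
its inclusion. This left adjoint preserves Dwyer maps, and $C\to C^\sharp$ is a
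$0$-equivalence. The proof of Theorem \ref{thm:model} therefore applies word for
word to $X\mapsto(FX)^\sharp$ and to the restriction of $U$. The resulting
structure is right proper, because $\pref A$ is, and because $U$ preserves
pullbacks and creates fibrations and weak equivalences.

For the last assertion, argue as in Theorem \ref{thm:main}, adding to $I$ the
generating cofibrations of \cite[Theorem 1.1]{OAI}. Pushouts along these are
homotopy pushouts, by the left properness proved there. They are thus preserved
by $L$, which is the localization functor of $\nCat{n}$ at the Thomason
equivalences by the above. Adding cofibrations removes fibrations, so right
properness is retained.
\end{proof}

\appendix

\section{Thin simplices and truncated orientals}

We prove here the statements on stratified sets used for Theorem
\ref{thm:street}. We use the facts recalled in \ref{par:facts} and the proof of
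Theorem \ref{thm:cell}.

\begin{lemma}\label{lem:A1}
\leavevmode
\begin{enumerate}
\item A $k$-complicial equivalence between $k$-trivial stratified sets is an
$\infty$-complicial equivalence.
\item The functor $\lambda\colon\Strat\to\CC_k$ is the localization at the
$k$-complicial equivalences.
\item If $C$ is unmarked, gaunt and of finite dimension, then
$\lambda N_sC\simeq LC$, naturally in $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(\emph a) Let $X$ be a saturated complicial set and $X'$ its largest $k$-trivial
stratified subset. If $K$ is $k$-trivial, so is $K\times\Delta^l_\sharp$. Hence
$\Hom(K\times\Delta^\bullet_\sharp,X)=\Hom(K\times\Delta^\bullet_\sharp,X')$,
and $X'$ is fibrant for the $k$-complicial structure.

(\emph b) We must show that, under the equivalence (S2) for $\Phi_\infty$, the
$k$-trivial saturated complicial sets correspond to the objects of $\CC_k$. The
left adjoint $\Psi_k$ of $\Phi_k$ is the restriction of that of $\Phi_\infty$.
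Its values are $k$-trivial, being colimits of objects
$N_sT\times\Delta^l_\sharp$ with $T\in\Theta_k$. By \ref{par:weak}, the
$\Psi_kZ$, for $Z$ cofibrant, correspond exactly to the objects of $\CC_k$. By
(\emph a), each $\Psi_kZ$ is $\infty$-complicially equivalent to its fibrant
replacement in the $k$-complicial structure. Conversely, by (S2) for $\Phi_k$
and by (\emph a), every fibrant object of that structure is
$\infty$-complicially equivalent to some $\Psi_kZ$.

(\emph c) By (S3), $N_sC$ is fibrant for $k=\infty$. We have
$N_sT\times\Delta^l_\sharp=N_s(T\times[l])$. By full faithfulness, maps from
this object to $N_sC$ are the $\infty$-functors $T\times\Delta_l\to C$ sending
marked cells to identities, that is, the $\infty$-functors $T\to C$. Thus
$\Phi_\infty N_sC=N_\Theta C$, and it remains to apply the reflection in
$\CC_k$.
\end{proof}

\begin{lemma}\label{lem:A2}
For $p\ge2$, the morphism $\On p\to\tau_{p-1}\On p$ is a $(p-1)$-equivalence.
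\end{lemma}

\begin{proof}
Take $n=p$ and $k=p-1$. By the proof of Theorem \ref{thm:cell}, it suffices to
show that $N_w\On p\to N_w\tau_{p-1}\On p$ is a $w$-equivalence. We have
\[ L(\Delta_{q_1}\wr\dots\wr\Delta_{q_p})\simeq
L(\Delta_{q_1}\wr\dots\wr\Delta_{q_{p-1}}) \]
naturally. So $\ell_w$ factors through the homotopy colimit in the last
variable, and it is enough to get a simplicial weak equivalence when
$q_1,\dots,q_{p-1}$ are fixed.

For a $p$-category $C$, the simplicial set $N_w(C)_{q_1,\dots,q_{p-1},\bullet}$
is the nerve of a sum of finite products of categories $\Homi_C(x,y)$, where $x$
and $y$ are parallel $(p-2)$-cells \cite[Corollary 3.7 and Proposition 3.9]{AM}.
Passing to $\tau_{p-1}C$ replaces each of these categories by its set of
components. For $C=\On p$, the only non-identity arrow in these categories is
the top cell, whose source and target are distinct. So each component is a point
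or $\Delta_1$, and is contractible.
\end{proof}

\begin{proposition}\label{prop:thin}
For $p\ge1$, the canonical map $\Delta^p_t\to N_s(\tau_{p-1}\On p)$ is an
$\infty$-complicial equivalence. Hence, by {\rm(S4)}, $a\to N_s(s'a)$ is an
$\infty$-complicial equivalence for every $a$ in $\tD$.
\end{proposition}

\begin{proof}
For $p=1$, this is the equivalence $\Delta^1_t\to\Delta^0$. Let $p\ge2$. The
$(p-1)$-category $\tau_{p-1}\On p$ is gaunt: it is obtained from $\On p$ by
identifying two parallel non-identity $(p-1)$-cells, and $\On p$ is gaunt.
Consider the commutative square
\[
\begin{array}{ccc}
\Delta^p&\longrightarrow&N_s\On p\\
\big\downarrow&&\big\downarrow\\
\Delta^p_t&\longrightarrow&N_s(\tau_{p-1}\On p)\,.
\end{array}
\]
The top map is a $(p-1)$-complicial equivalence by (S4), the left one by (S1),
and the right one by Lemmas \ref{lem:A1} and \ref{lem:A2}. So the bottom map is
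one too. Its source and target are $(p-1)$-trivial, and Lemma
\ref{lem:A1}(\emph a) concludes the proof.
\end{proof}

\end{document}
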